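\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Stab}{Stab}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\rT}{\mathrm{T}}

\begin{document}

\title{On torus actions on homology projective spaces}
\author{Claude}
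\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a smooth complex projective variety with the Betti numbers of $\bP^n$ and an effective action of a three-dimensional torus is a projective space or an odd-dimensional quadric. The bound three is optimal. If the variety has the integral cohomology ring of $\bP^n$, then a two-dimensional torus already forces it to be $\bP^n$. This proves the conjectures of Fujita and Petrie, in all dimensions, for projective manifolds with an effective action of a two-dimensional algebraic torus.
\end{abstract}

\maketitle

\section{Introduction}
\label{section:introduction}

The problem of recognising projective space from its topology begins with the theorem of Hirzebruch--Kodaira \cite{HK} and Yau \cite{Yau} that a K\"ahler manifold homeomorphic to $\bP^n$ is isomorphic to it. The proof needs the Pontryagin classes, and much less is known when only the cohomology is given. Fujita \cite{Fu} conjectured that a Fano manifold with the integral cohomology ring of $\bP^n$ is $\bP^n$, and proved this for $n \leq 5$; see \cite{LW} for $n=6$. On the topological side, Petrie \cite{Pe72} conjectured that a homotopy $\bP^n$ with a non-trivial circle action has the standard Pontryagin classes. He proved this for actions of an $n$-dimensional torus \cite{Pe73}, and Dessai and Wilking \cite{DW} proved it for an $r$-dimensional torus with $n < 4r-2$.

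If only the Betti numbers are prescribed, further examples appear. Among them are the odd-dimensional quadrics, the Fano threefolds $V_5$ and $V_{22}$, and the five-dimensional adjoint variety of type $\mathrm{G}_2$. Tolman \cite{To} raised the problem of describing such manifolds in the presence of a Hamiltonian circle action, and determined their cohomology rings and Chern classes for $n=3$. Later results concern the case $n=4$ with isolated fixed points \cite{GS,JT}, circle actions with two fixed components \cite{LT}, and GKM actions under additional assumptions \cite{Mo}. As far as we know, all previous results valid in every dimension either restrict the fixed point data or require a torus whose dimension grows with $n$.

In this paper we solve the classification problem for projective manifolds with a torus of dimension at least three, with no assumption on the fixed locus. Let us fix the terminology. A \textsf{homology projective space} is a smooth connected complex projective variety $X$ whose Betti numbers are those of $\bP^n$, where $n = \dim X$. The group $H^2(X,\bZ)$ modulo torsion is then generated by the class of an ample line bundle $\cL$, and we call $\cL^n$ the \textsf{degree} of $X$.

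\begin{theorem}\label{theorem:rank-three}
Let $X$ be a homology projective space of dimension $n$ with an effective action of $\Gm^3$. Then either $X \cong \bP^n$, or $n$ is odd and $X$ is a smooth quadric.
\end{theorem}

The adjoint variety of type $\mathrm{G}_2$ shows that $\Gm^3$ cannot be replaced by $\Gm^2$. That variety has degree $18$. In degree one the smaller torus is enough.

\begin{theorem}\label{theorem:rank-two}
Let $X$ be a homology projective space of dimension $n$ and degree one with an effective action of $\Gm^2$. Then $X \cong \bP^n$.
\end{theorem}

A compact K\"ahler manifold with $b_1=0$ and $b_2=1$ is projective, and the identity component of its automorphism group is a linear algebraic group. A holomorphic action of a compact torus therefore extends to its complexification, and we obtain the following case of the conjectures of Fujita and Petrie.

\begin{corollary}
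A compact K\"ahler manifold with the integral cohomology ring of $\bP^n$ and an effective holomorphic action of $S^1 \times S^1$ is isomorphic to $\bP^n$.
\end{corollary}

Another source of homology projective spaces is the theory of derived categories. A smooth projective $n$-fold with a full exceptional collection of length $n+1$ is called a \textsf{minifold}. These are classified for $n \leq 4$ in \cite{GKMS}. By additivity of Hochschild homology, the Betti numbers of a minifold add up to $n+1$, so Theorem~\ref{theorem:rank-three} applies.

\begin{corollary}
The only minifolds whose automorphism group contains a three-dimensional torus are projective spaces and odd-dimensional quadrics.
\end{corollary}

\begin{remark}
Our results leave two cases open. We do not prove Theorem~\ref{theorem:rank-two} for a one-dimensional torus, which would be Petrie's conjecture in full for algebraic actions; Proposition~\ref{proposition:two-components} is a partial result in this direction. Nor do we classify homology projective spaces of higher degree whose automorphism group has rank one or two.
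\end{remark}

Both proofs work with the finite set $A$ of weights of the torus on the fibres of $\cL^{-1}$ at fixed points. Lines and planes spanned by $A$ correspond to fixed components of subtori, and these are again homology projective spaces. This point of view goes back to Hsiang \cite{Hs}; see \cite{BWW} for its use in algebraic geometry. Our main tool is that, under a numerical condition, the affine cone over such a component appears as a set-theoretic complete intersection in a Bia\l{}ynicki-Birula cell of a neighbouring one.

For Theorem~\ref{theorem:rank-two} we use these cones to produce sections of $\cL$, and conclude by the extremal argument from Kelly's proof of the Sylvester--Gallai theorem. For Theorem~\ref{theorem:rank-three} we use the connectivity of their links to show that, when the degree exceeds one, the set $A$ has a centre. Theorem~\ref{theorem:rank-two} applies to the planes that miss the centre, and this allows us to compute the index of $X$.

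Here is the plan of the paper. In \S\ref{section:preliminaries} we fix notation for torus actions and construct the cones. Theorem~\ref{theorem:rank-two} is proved in \S\ref{section:degree-one}, and Theorem~\ref{theorem:rank-three} in \S\ref{section:classification}.

\section{Preliminaries}
\label{section:preliminaries}

All varieties are defined over $\bC$. Homology has integer coefficients unless stated otherwise. We use two classical characterisations of projective spaces.

\begin{theorem}[Kobayashi--Ochiai \cite{KO}]\label{theorem:KO}
Let $\cL$ be an ample line bundle on a smooth projective variety $X$ of dimension $n$.
\begin{enumerate}
\item If $\cL^n = 1$ and $h^0(X,\cL) \geq n+1$, then $X \cong \bP^n$.
\item If $-K_X$ is numerically equivalent to $\iota \cL$ for an integer $\iota \geq n$, then $X$ is a projective space or a quadric. It is a projective space if $\iota \geq n+1$.
\end{enumerate}
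\end{theorem}

\begin{theorem}[Lazarsfeld {\cite[Theorem 4.1]{La}}]\label{theorem:lazarsfeld}
A smooth projective variety of dimension $m$ that receives a surjective morphism from $\bP^m$ is isomorphic to $\bP^m$.
\end{theorem}

\subsection{Generalities on torus actions}
\label{subsection:generalities}

Let a torus $\rT$ with character lattice $M$ act on a smooth projective variety $X$, and let $\cL$ be a linearised ample line bundle. For a subvariety $Y \subset X$ we denote by $\widehat{Y}$ the complement of the zero section in the total space of $\cL^{-1}|_Y$. Sections of $\cL^N$ on $Y$ are regarded as functions on $\widehat{Y}$ that are homogeneous of degree $N$ along the fibres. A function $f$ has \textsf{weight} $w \in M$ if $f(t \cdot x) = t^w f(x)$.

For a fixed point $x$ let $\mu(x) \in M$ be the character by which $\rT$ acts on the fibre of $\cL^{-1}$. We put
\begin{equation*}
A = \mu(X^{\rT}), \qquad F_a = \mu^{-1}(a), \qquad m_a = \dim F_a + 1 \qquad (a \in A).
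\end{equation*}
For $N \gg 0$ and each $a \in A$ we can choose sections
\begin{equation}\label{eq:sections}
s_{a,1}, \dots, s_{a,m_a} \in H^0(X, \cL^N)
\end{equation}
of weight $Na$ with no common zero on $F_a$. They vanish on $F_b$ for $b \neq a$. Taken together for all $a$, the sections \eqref{eq:sections} have no common zero on $X$, since their zero locus is closed, invariant and has no fixed point.

Assume for the rest of this subsection that $\rT = \Gm$, so that $M = \bZ$. For $x \in X$ put $x^- = \lim_{t \to 0} t \cdot x$ and $x^+ = \lim_{t \to \infty} t \cdot x$, and let
\begin{equation*}
U_a = \{ x \mid x^- \in F_a \}, \qquad D_a = \{ x \mid x^+ \in F_a \}.
\end{equation*}
By \cite{BB} these are locally closed subvarieties, and their projections to $F_a$ are equivariantly Zariski locally trivial. The fibres $U_y$ and $D_y$ over $y \in F_a$ are equivariantly isomorphic to the positive and the negative part of the representation $T_yX$. The projections lift to morphisms
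\begin{equation*}
\widehat{U}_a \to \widehat{F}_a, \quad \hat{x} \mapsto \hat{x}^- = \lim_{t \to 0} t^{-a}(t \cdot \hat{x}),
\qquad
\widehat{D}_a \to \widehat{F}_a, \quad \hat{x} \mapsto \hat{x}^+ = \lim_{t \to \infty} t^{-a}(t \cdot \hat{x}),
\end{equation*}
which identify $\cL$ on each cell with the pullback of $\cL|_{F_a}$. It follows that a section $s$ of $\cL^N$ of weight $w$, defined on an invariant closed subvariety containing $x$, satisfies
\begin{equation}\label{eq:weight-range}
s(x) \neq 0 \quad \Longrightarrow \quad N\mu(x^-) \leq w \leq N\mu(x^+).
\end{equation}
If $x$ is not fixed, then pulling $\cL$ back along the extension $\bP^1 \to X$ of the orbit map gives
\begin{equation}\label{eq:orbit-degree}
\mu(x^+) - \mu(x^-) = |\Stab(x)| \cdot \deg \big( \cL|_{\overline{\rT x}} \big).
\end{equation}
Applying this to the coordinate axes of $U_y$ and $D_y$, we see that
\begin{equation}\label{eq:tangent-bound}
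\min A \leq a + w \leq \max A \qquad \text{for every weight $w$ of $T_yX$, $y \in F_a$.}
\end{equation}

The sets $X_{\leq a} = \bigcup_{b \leq a} D_b$ are closed, since by \eqref{eq:weight-range} they are cut out by the sections $s_{b,i}$ with $b > a$. The homology basis theorem \cite{CS} says that the resulting filtration of $H_\bullet(X)$ splits, and that its graded pieces are the Borel--Moore homology groups of the cells $D_a$. These are the homology groups of the components of $F_a$, shifted by the real dimension of the fibres. In particular, $X$ and $X^{\rT}$ have the same total Betti number. The last statement holds for any torus, as one sees by choosing a general one-parameter subgroup.

\subsection{The case of homology projective spaces}

From now on $X$ is a homology projective space of dimension $n$; a point is allowed. In this section $\cL$ is any ample line bundle, and $h = c_1(\cL)$. Modulo torsion, the map
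\begin{equation*}
\cap \, h \colon H_{2j}(X) \to H_{2j-2}(X), \qquad 1 \leq j \leq n,
\end{equation*}
is an injection of infinite cyclic groups. We denote its index by $r_j(X)$. Poincar\'e duality gives
\begin{equation}\label{eq:duality}
r_j(X) = r_{n+1-j}(X), \qquad \cL^n = r_1(X) \cdots r_n(X).
\end{equation}
For subvarieties of $X$, these numbers and the degree are always taken with respect to the restriction of $\cL$.

The next two lemmas are essentially known, cf.\ \cite{Hs,To}. We include short proofs.

\begin{lemma}\label{lemma:components}
For any torus action on $X$, each $F_a$ is a homology projective space, and $\sum_{a \in A} m_a = n+1$.
\end{lemma}

\begin{proof}
The sections \eqref{eq:sections} have no common zero and $\cL$ is ample, so $\sum m_a \geq n+1$. The total Betti number of $F_a$ is at least $m_a$, with equality only if $F_a$ is connected and has the Betti numbers of a projective space. These total Betti numbers add up to $n+1$, so equality holds everywhere.
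\end{proof}

We regard $A$ as a configuration of $n+1$ points in $M_{\bR}$, in which $a$ has multiplicity $m_a$. Let $\Pi \subset M_{\bR}$ be a rational affine subspace meeting $A$. Applying the lemma to the subtorus annihilating the directions of $\Pi$, we obtain a $\rT$-invariant homology projective space
\begin{equation*}
X_\Pi \subset X \qquad \text{with} \qquad (X_\Pi)^{\rT} = \bigsqcup_{a \in A \cap \Pi} F_a .
\end{equation*}
Its tangent space at a fixed point is the sum of the weight spaces of $T_X$ whose weights are parallel to $\Pi$. We have $X_\Pi = X$ if and only if $A \subset \Pi$. Hence the action has finite kernel if and only if $A$ affinely spans $M_{\bR}$.

For $\rT = \Gm$ we put $l_a = \sum_{b < a} m_b$.

\begin{lemma}\label{lemma:indices}
Let $\rT = \Gm$ and $y \in F_a$.
\begin{enumerate}
\item We have $\dim D_y = l_a$ and $\dim U_y = n+1-l_a-m_a$.
\item The closures of $D_y$ and $U_y$ generate, modulo torsion, the homology groups of $X$ of the respective dimensions.
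\item We have $r_j(F_a) = r_{l_a+j}(X)$ for $1 \leq j \leq \dim F_a$.
\end{enumerate}
\end{lemma}

\begin{proof}
The only common zero on $D_y$ of the sections $s_{b,i}$ with $b<a$ is $y$. Thus $\dim D_y \leq l_a$, and similarly $\dim U_y \leq n+1-l_a-m_a$. The two dimensions add up to $n+1-m_a$, which proves~(1).

The graded pieces of the split filtration of $H_\bullet(X)$ are therefore $H_{\bullet - 2l_a}(F_a)$, and in each even degree exactly one of them has positive rank. The operator $\cap\, h$ preserves the filtration and acts on the graded pieces as $\cap \, h|_{F_a}$. This proves (3). The class of $\overline{D_y}$ maps to the generator of $H_0(F_a)$, which gives (2) for $D_y$. For $U_y$ we invert the action.
\end{proof}

\subsection{Cones over fixed components}

Let $\rT = \Gm$, let $b < a$ be consecutive elements of $A$, and fix $y \in F_b$. Consider the set
\begin{equation*}
Z_y = \{y\} \cup (U_y \cap D_a) \subset U_y .
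\end{equation*}
Choose a point $\hat{y} \in \widehat{X}$ over $y$. Each $z \in U_y$ has a unique lift $\hat{z}$ with $\hat{z}^- = \hat{y}$. This trivialises $\cL$ on $U_y$ and defines a morphism
\begin{equation}\label{eq:pi}
\pi \colon Z_y \setminus \{y\} \to \widehat{F}_a, \quad z \mapsto \hat{z}^+, \qquad \text{with} \qquad \pi(t \cdot z) = t^{a-b} \pi(z).
\end{equation}

\begin{proposition}\label{proposition:cone}
\
\begin{enumerate}
\item The set $Z_y$ is the zero locus of $\dim U_y - m_a$ weighted homogeneous polynomials on $U_y$, and $\pi$ is finite.
\item If $r_{l_a}(X) = 1$, then $\pi$ is an isomorphism for the reduced structure on $Z_y$. In particular, every point of $Z_y \setminus \{y\}$ has stabiliser of order $a-b$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) The set $Z_y = U_y \cap X_{\leq a}$ is cut out by the sections $s_{a',i}$ with $a' > a$. By Lemma~\ref{lemma:indices}(1) there are $\dim U_y - m_a$ of them. The sections $s_{a,i}$ are weighted homogeneous functions on $Z_y$ whose only common zero is $y$, so they define a finite morphism $Z_y \to \bA^{m_a}$. Away from $y$ this morphism factors through $\pi$. Hence $\pi$ is finite.

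(2) Let $x \in F_a$, and put $P = \overline{D_x}$ and $Q = \overline{U_y}$. Their dimensions are $l_a$ and $n+1-l_a$. By Lemma~\ref{lemma:indices}(2) and Poincar\'e duality,
\begin{equation*}
h \cdot [P] \cdot [Q] = r_{l_a}(X) = 1.
\end{equation*}
A point $z \in P \setminus D_x$ has $\mu(z^+) \leq b$, so it lies on $Q$ only if $z = y$. Similarly, a point of $Q \setminus U_y$ lies on $P$ only if it is $x$. Apart from $x$ and $y$, the intersection $P \cap Q$ thus consists of the orbits going from $y$ to $x$. By (1) there are finitely many of these. The intersection is therefore proper, and each orbit closure enters with positive multiplicity. It follows that there is exactly one such orbit and that its closure has degree one. By \eqref{eq:orbit-degree} its stabiliser has order $a-b$.

Now \eqref{eq:pi} shows that $\pi$ is bijective. A finite bijective morphism from a reduced scheme onto a smooth complex variety is an isomorphism.
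\end{proof}

\begin{corollary}\label{corollary:lefschetz}
Let $\Gm$ act non-trivially on $X$, and let $a \in A$.
\begin{enumerate}
\item If $a$ is the smallest or the largest element of $A$, then $F_a$ is a projective space.
\item If $l_a \geq 1$ and $r_{l_a}(X) = 1$, then $r_j(F_a) = 1$ for all $j \neq m_a/2$.
\end{enumerate}
\end{corollary}

\begin{proof}
(1) Inverting the action if necessary, assume that $a$ is the largest element. Then $Z_y = U_y$ has dimension $m_a$, and $\pi$ induces a finite surjection from a weighted projective space onto $F_a$. A weighted projective space is a finite quotient of an ordinary one, so Theorem~\ref{theorem:lazarsfeld} applies.

(2) We use the homological form of Hamm's connectivity theorem \cite{Ha}, whose proof we recall. Put $q = \dim U_y$, and let $\Sigma$ be the intersection of $Z_y$ with the unit sphere $S^{2q-1} \subset U_y$. The complement $S^{2q-1} \setminus \Sigma$ is homotopy equivalent to $U_y \setminus Z_y$, which is a union of $q-m_a$ affine open subsets. By the Andreotti--Frankel theorem \cite{AF} and the Mayer--Vietoris sequence, it has no cohomology in degrees $\geq 2q-m_a$. Alexander duality gives
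\begin{equation*}
H_i(\Sigma) = 0 \qquad \text{for} \quad 1 \leq i \leq m_a-2.
\end{equation*}
By Proposition~\ref{proposition:cone}(2), $\Sigma$ is homotopy equivalent to $\widehat{F}_a$. The Gysin sequence
\begin{equation*}
H_{2j}(F_a) \xrightarrow{\ \cap\, h\ } H_{2j-2}(F_a) \longrightarrow H_{2j-1}(\widehat{F}_a)
\end{equation*}
shows that $r_j(F_a) = 1$ for $j < m_a/2$. For $j > m_a/2$ we use \eqref{eq:duality}.
\end{proof}

\section{Varieties of degree one}
\label{section:degree-one}

Throughout this section $\cL^n = 1$. Then all $r_j(X)$ are equal to $1$, so Proposition~\ref{proposition:cone}(2) always applies. By Lemma~\ref{lemma:indices}(3), the fixed components of any one-parameter subgroup again have degree one.

We say that $a \in A$ is \textsf{free} for $X$ if the linear system $|\cL|$ on $X$ has no base points on $F_a$. We first treat actions of $\Gm$ for which almost all weights are free, and then reduce Theorem~\ref{theorem:rank-two} to this case.

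\subsection{One-dimensional tori}

\begin{proposition}\label{proposition:two-components}
Let $\Gm$ act non-trivially on a homology projective space $X$ with $\cL^n=1$. Assume that all elements of $A$ are free, with the possible exception of two consecutive ones. Then $X \cong \bP^n$.
\end{proposition}

\begin{proof}
The base locus of $|\cL|$ is closed and invariant. If all weights are free, it is empty, and we conclude by Theorem~\ref{theorem:KO}(1). Otherwise let $a \leq a'$ be the smallest and the largest non-free weight. They are equal or consecutive.

For a free weight $b$, the bundle $\cL|_{F_b}$ is globally generated of degree one, so $F_b$ is a projective space. In \eqref{eq:sections} we replace the $s_{b,i}$ by sections of $\cL$ of weight $b$ that restrict to a basis of $H^0(F_b,\cL)$. We call these the \textsf{linear sections}.

The $n+1$ chosen sections still have no common zero. Hence any $p \leq n$ linear sections cut out a complete intersection $C$ of codimension $p$. It is Cohen--Macaulay of degree one, and therefore integral. The variety $X$ is uniruled with $b_2=1$, so it is Fano, and Kodaira vanishing gives $H^i(X,\cL^j) = 0$ for $0<i<n$ and all $j$. The Koszul complex then shows that
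\begin{equation}\label{eq:lifting}
H^0(X,\cL) \to H^0(C,\cL) \quad \text{is surjective if } \dim C \geq 1.
\end{equation}

Put
\begin{equation*}
u = a - \min A, \qquad \gamma = a'-a, \qquad u' = \max A - a'.
\end{equation*}
Inverting the action if necessary, we assume $u \geq u'$. We consider two cases.

\medskip
\noindent \emph{Case $u > \gamma$.} Change the linearisation so that $\min A = 0$. Then $a = u$, and
\begin{equation}\label{eq:case-one}
a' < 2a, \qquad \max A \leq a + a'.
\end{equation}
The weight $0$ is free. Put $s = s_{0,1}$, and let $y \in F_0$ be the point where the other sections $s_{0,i}$ vanish. Let $C$ be cut out by all linear sections except $s$, and let $J \subset C$ be the divisor of $s$. Both $C$ and $J$ are integral, and $\dim C \geq 1$. The fixed locus of $J$ is $F_a \cup F_{a'}$, and that of $C$ has the additional point $y$.

The scheme $C \setminus J$ is the closed subscheme of $U_y$ defined by the functions $s_{b,i}/s$, where $b>0$ is free. By \eqref{eq:tangent-bound} and \eqref{eq:case-one}, its coordinate ring $R$ is a positively graded algebra with generators and relations of weight at most $a+a'$.

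Let $f \in R$ be a non-zero element of weight $w>0$. Write $f = g/s^j$ with $g \in H^0(C,\cL^j)$ and $j$ minimal. Then $j \geq 1$, and $g$ is a section of weight $w$ that does not vanish identically on $J$. From \eqref{eq:weight-range} we get
\begin{equation}\label{eq:pole}
w \geq ja .
\end{equation}

Now take a minimal homogeneous presentation of $R$. By \eqref{eq:pole}, all generators have weight at least $a$. The relations have no linear terms and have weight at most $a+a'$. So a generator of weight $w > a'$ occurs in no relation, and the corresponding coordinate axis lies in $C$. By \eqref{eq:orbit-degree}, this axis ends at a fixed point of $C$ of weight at least $w > a'$, and there is no such point.

Thus all generators have weight at most $a' < 2a$. By \eqref{eq:pole} they are of the form $g/s$ with $g \in H^0(C,\cL)$. There are at least $\dim C$ of them, and together with $1$ they are linearly independent. Hence $h^0(C,\cL) \geq \dim C+1$. Adding the equations of $C$ and using \eqref{eq:lifting}, we obtain $h^0(X,\cL) \geq n+1$, and Theorem~\ref{theorem:KO}(1) applies.

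\medskip
\noindent \emph{Case $u \leq \gamma$.} Here $u' \leq \gamma$, and $\gamma > 0$ because the action is non-trivial. We show that $a'$ is free, so that this case does not occur.

Let $J$ be cut out by all linear sections. It consists of $F_a$, $F_{a'}$ and the orbits joining them, and $\dim J \geq 1$. Choose a basis $\sigma_1,\sigma_2,\dots$ of $H^0(F_{a'},\cL)$. The formula $\hat{z} \mapsto \sigma_j(\hat{z}^+)$ extends $\sigma_j$ to $J \setminus F_a$. We claim that this extension is regular on all of $J$.

Let $V \subset F_a$ be an affine open subset over which $U_a$ and $\cL$ are trivial, and let $J_V$ be the part of $J \cap U_a$ lying over $V$. By Proposition~\ref{proposition:cone}(2), the maps \eqref{eq:pi} combine into a bijective morphism
\begin{equation*}
J_V \setminus V \longrightarrow V \times \widehat{F}_{a'} .
\end{equation*}
It is an isomorphism by Zariski's main theorem. Let $f_i$ be the fibre coordinates of weight $\gamma$ on $U_a|_V$. On $J_V \setminus V$ we can write
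\begin{equation*}
f_i = \sum_j c_{ij} \sigma_j, \qquad c_{ij} \in \cO(V).
\end{equation*}

By \eqref{eq:tangent-bound}, all fibre coordinates have weight at most $\gamma+u' \leq 2\gamma$. Each point of $J_V \setminus V$ has stabiliser of order exactly $\gamma$. The coordinates that are non-zero at this point thus have weight $\gamma$ or $2\gamma$, and at least one has weight $\gamma$. So for every $y \in V$ the sections $\sum_j c_{ij}(y)\sigma_j$ have no common zero on $F_{a'}$.

Since $F_{a'}$ has degree one, it is a projective space with $\cL|_{F_{a'}} = \cO(1)$, and these sections span $H^0(F_{a'},\cL)$. The matrix $(c_{ij})$ therefore has a left inverse over $\cO(V)$. This expresses the $\sigma_j$ through the $f_i$ and proves the claim. By \eqref{eq:lifting} the $\sigma_j$ extend to $X$, so $a'$ is free.
\end{proof}

\subsection{Proof of Theorem~\ref{theorem:rank-two}}

Let $\dim \rT = 2$, and let the action have finite kernel. Then $A$ spans the plane $M_{\bR}$, on which we fix a Euclidean metric. The following lemma carries information from one line to another.

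\begin{lemma}\label{lemma:transfer}
Let $\ell$ be a line spanned by points of $A$, and let $b \in A \setminus \ell$ be a point at minimal distance from $\ell$. Let $a \in A \cap \ell$, and let $\ell'$ be the line through $a$ and $b$. If $X_{\ell'}$ is a projective space, then $a$ is free for $X_\ell$.
\end{lemma}

\begin{proof}
Choose a one-parameter subgroup $\xi$ that is constant on $\ell$ and has $\gamma = \xi(a)-\xi(b) > 0$. Then $X_\ell$ is a fixed component of $\xi$, and $F_b$ lies in the preceding one. Fix $y \in F_b$ and consider $Z_y \subset U_y$ for the action of $\xi$. Proposition~\ref{proposition:cone}(2) gives $Z_y \setminus \{y\} \cong \widehat{X}_\ell$.

Let $x \in F_a$. The line through $x$ and $y$ in the projective space $X_{\ell'}$ is invariant. Removing $x$ from it, we get a closed affine line in $Z_y$ with a coordinate of weight $\gamma$. Extend this coordinate to a polynomial of weight $\gamma$ on $U_y$. By \eqref{eq:pi}, its restriction to $Z_y \setminus \{y\}$ is a section of $\cL$ on $X_\ell$, and this section does not vanish at $x$.
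\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:rank-two}]
Call a line $\ell$ spanned by points of $A$ \textsf{exotic} if $X_\ell$ is not a projective space. We show that there are no exotic lines by the argument of L.~M.~Kelly (see \cite{Co}). Suppose there are some. Choose an exotic line $\ell$ and a point $b \in A \setminus \ell$ with the smallest possible distance between them. Let $p \in \ell$ be the foot of the perpendicular from $b$.

Let $a \in A \cap \ell$ be non-free for $X_\ell$. By Lemma~\ref{lemma:transfer} the line $ab$ is exotic. Any point $a' \neq a$ of $A$ on the closed segment $[p,a]$ would satisfy
\begin{equation*}
0 < \operatorname{dist}(a', ab) \leq \operatorname{dist}(p, ab) < \operatorname{dist}(p,b) = \operatorname{dist}(b,\ell),
\end{equation*}
contrary to our choice. So there is no such point. It follows that at most two points of $A \cap \ell$ are non-free for $X_\ell$, and if there are two, they are consecutive. Proposition~\ref{proposition:two-components}, applied to a one-parameter subgroup that is not constant on $\ell$, shows that $\ell$ is not exotic. This is a contradiction.

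Every non-zero tangent weight at $F_a$ belongs to exactly one $X_\ell$, and each $X_\ell$ is a projective space polarised by $\cO(1)$. Hence the non-zero tangent weights at $F_a$ are the vectors $b-a$ for $b \in A \setminus \{a\}$, with multiplicities $m_b$. The weight of $-K_X$ at $F_a$ is then $\sum_b m_b b - (n+1)a$, while that of $\cL$ is $-a$. So $-K_X$ has degree $n+1$ on a line joining two fixed components, and Theorem~\ref{theorem:KO}(2) gives $X \cong \bP^n$.
\end{proof}

\section{Proof of the classification}
\label{section:classification}

Here we prove Theorem~\ref{theorem:rank-three}. Let $\dim \rT = 3$, so that $A$ spans $M_{\bR} \cong \bR^3$. Let $\cL$ generate $H^2(X,\bZ)$ modulo torsion, so that $r_1(X) = 1$. By Theorem~\ref{theorem:rank-two} we may assume $\cL^n > 1$. We put
\begin{equation*}
k = \min \{ j \mid r_j(X) > 1 \} \geq 2.
\end{equation*}
In \S\ref{subsection:centre} we find the centre of $A$. In \S\ref{subsection:tangent} we use it to determine the tangent weights up to one integer parameter, and in \S\ref{subsection:end} we bound this parameter.

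\subsection{The centre of the configuration}
\label{subsection:centre}

For a non-zero linear function $\xi$ on $M_{\bR}$, let
\begin{equation*}
\xi_1 \leq \xi_2 \leq \dots \leq \xi_{n+1}
\end{equation*}
be its values on $A$, listed with multiplicities. They depend continuously on $\xi$. A \textsf{level} of $\xi$ is a plane $\{ \xi = v \}$ that meets $A$. We call it \textsf{critical} if $\xi_k = v = \xi_{k+1}$. For $a \in A$ we put
\begin{equation*}
\beta(a,\xi) = \sum_{b \in A} m_b \sgn \big( \xi(b)-\xi(a) \big).
\end{equation*}

\begin{lemma}\label{lemma:critical}
The level of $\xi$ through $a$ is critical if and only if $\beta(a,\xi) = n+1-2k$.
\end{lemma}

\begin{proof}
Both conditions depend only on the ordering, with ties, that $\xi$ induces on $A$. So we may assume that $\xi$ is a one-parameter subgroup. Let $F$ be its fixed component corresponding to the given level. Let $m = \dim F+1$, and let $l$ be the total multiplicity of the lower levels. Then $\beta(a,\xi) = n+1-2l-m$, and the level is critical if and only if $l < k < l+m$. We have to show that this is equivalent to $k-l = m/2$. One implication is clear.

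Suppose that $l<k<l+m$. Lemma~\ref{lemma:indices}(3) gives $r_{k-l}(F) = r_k(X) > 1$. If $l = 0$, then $F$ is a projective space by Corollary~\ref{corollary:lefschetz}(1). In that case $r_k(F) = r_1(F) = r_1(X) = 1$, a contradiction. Thus $1 \leq l < k$, and so $r_l(X) = 1$. Corollary~\ref{corollary:lefschetz}(2) now gives $k-l = m/2$.
\end{proof}

A line $\ell$ through a point $a \in A$ is called \textsf{balanced} if $\beta(a,\xi) = 0$ for all $\xi$ constant on $\ell$. The next lemma is the place where two dimensions would not be enough.

\begin{lemma}\label{lemma:balanced}
We have $n+1 = 2k$. Moreover, if a line $\ell$ lies in a critical level and contains all points of $A$ on that level, then $\ell$ is balanced.
\end{lemma}

\begin{proof}
Let $\ell$ be such a line, and let $a \in A \cap \ell$. Up to positive multiples, the non-zero linear functions constant on $\ell$ form a circle. For finitely many of them, the level through $\ell$ contains a point of $A \setminus \ell$. These divide the circle into open arcs. The function $\beta(a,-)$ is constant on each arc, and its value at a dividing point is the average of its values on the two adjacent arcs.

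By assumption and Lemma~\ref{lemma:critical}, the value is $n+1-2k$ on some arc. Being critical is a closed condition, so the same value is taken at the ends of this arc. By the averaging property it is also taken on the adjacent arcs. Going round the circle, we see that $\beta(a,-)$ is identically equal to $n+1-2k$. Since $\beta(a,-\xi) = -\beta(a,\xi)$, this constant is zero.

It remains to find one such line. Choose a two-dimensional space $\Xi$ of linear functions in which no non-zero element is constant on three non-collinear points of $A$. If $\xi_k < \xi_{k+1}$ held on all of $\Xi \setminus \{0\}$, then the $k$ lowest points would be the same for all these $\xi$. This is impossible, as one sees by comparing $\xi$ and $-\xi$. So some $\xi \in \Xi$ has a critical level, and the points of $A$ on it are collinear.
\end{proof}

\begin{proposition}\label{proposition:centre}
There is a point $c \in M_{\bR}$ with the following property. For every rational line $\ell$ that meets $A$ and does not contain $c$, the variety $X_\ell$ is a projective space and $\cL|_{X_\ell} = \cO(1)$.
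\end{proposition}

\begin{proof}
Every $a \in A$ lies on a balanced line. Indeed, let $\Xi$ be as above. The conditions $\xi(a) \leq \xi_k$ and $\xi(a) \geq \xi_{k+1}$ define two closed subsets covering $\Xi \setminus \{0\}$. As $n+1 = 2k$, they are exchanged by $\xi \mapsto -\xi$. So both are non-empty, and they intersect. For $\xi$ in the intersection, the level through $a$ is critical and Lemma~\ref{lemma:balanced} applies.

Any two balanced lines meet. Otherwise some $\xi$ would be constant on both, with different values. This is impossible, because $\beta(a,\xi)$ is a strictly decreasing function of $\xi(a)$. The balanced lines cover $A$, so they do not lie in one plane. Lines that meet pairwise and are not coplanar have a common point, and we call it $c$.

Every critical level $\Pi$ of a function $\xi$ contains $c$. Indeed, let $m$ be the total multiplicity of $A \cap \Pi$. By Lemma~\ref{lemma:critical} it is even, and the total multiplicity below $\Pi$ is $k-m/2$. Rotating a non-constant affine function on $\Pi$ to its negative, as at the end of the previous proof, we find one whose two middle values on $A \cap \Pi$ coincide. Extend its linear part to a linear function $\eta$ on $M_{\bR}$. For small $\varepsilon > 0$ the function $\xi + \varepsilon\eta$ has a critical level, whose points of $A$ all lie on its line of intersection with $\Pi$. This line is balanced, so $c \in \Pi$.

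By \eqref{eq:duality} and $n+1=2k$, we have $r_j(X) = 1$ for all $j \neq k$. Let $\Pi$ be a plane spanned by points of $A$ and not containing $c$. It is not critical, so $X_\Pi$ has degree one by Lemma~\ref{lemma:indices}(3). The torus $\rT$ acts on $X_\Pi$ through a two-dimensional quotient, so $X_\Pi$ is a projective space by Theorem~\ref{theorem:rank-two}.

Finally, let $\ell$ be as in the statement. Since $A$ spans $M_{\bR}$, the set $A \cap \ell$ lies in a plane $\Pi$ of this kind. Then $X_\ell$ is a linear subspace of $X_\Pi$.
\end{proof}

In particular, $F_a$ is a projective space polarised by $\cO(1)$ for every $a \in A \setminus \{c\}$.

\subsection{Tangent weights}
\label{subsection:tangent}

Let $\bC_b$ be the one-dimensional representation of weight $b$. The failure of the Euler sequence on $X$ is measured by the class
\begin{equation*}
\Psi = [T_X] + [\cO_X] - \sum_{b \in A} m_b \, [\cL \otimes \bC_b] \in K_0^{\rT}(X),
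\end{equation*}
which has rank zero. Its restriction to $F_a$ is a sum of weight components, each lying in $K_0(F_a)$.

Let $a \neq c$, and let $\ell$ be a rational line through $a$ that misses $c$. By Proposition~\ref{proposition:centre} and the Euler sequence on $X_\ell$, all components of $\Psi|_{F_a}$ with weight parallel to $\ell$ vanish, including that of weight zero. So only the weights $\rho(c-a)$ with $\rho \in \bR \setminus \{0\}$ can occur. We denote the corresponding components by $\Psi_{a,\rho}$.

\begin{lemma}\label{lemma:tangent}
There is an integer $e$ such that the following hold for all $a \in A \setminus \{c\}$.
\begin{enumerate}
\item We have $\rk \Psi_{a,1} = e$, $\rk \Psi_{a,2} = -e$, and $\rk \Psi_{a,\rho} = 0$ for $\rho \neq 1,2$.
\item If $e \neq 0$, then $\ch (\Psi_{a,2} \otimes \cL^{-2}) = -e$ in $H^\bullet(F_a,\bQ)$.
\end{enumerate}
\end{lemma}

\begin{proof}
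Let $a,b \in A$ be such that $a,b,c$ are not collinear. Let $\Lambda$ be the linear span of $F_a$ and $F_b$ in the projective space corresponding to the line $ab$. The kernel $\Gamma \subset \rT$ of the character $b-a$ acts trivially on $\Lambda$.

Suppose that $\rho(c-a) \in M$, and let $\Theta_\rho \in K_0^{\rT}(\Lambda)$ be the part of $\Psi|_\Lambda$ on which $\Gamma$ acts by this character. Its restrictions to $F_a$ and $F_b$ collect the components of weights
\begin{equation*}
\rho(c-a) + j(b-a) = \rho(c-b) + (\rho+j)(b-a), \qquad j \in \bZ.
\end{equation*}
Hence $\Theta_\rho|_{F_a} = \Psi_{a,\rho}$. The restriction $\Theta_\rho|_{F_b}$ equals $\Psi_{b,\rho}$ if $\rho \in \bZ$, and is zero otherwise.

(1) Comparing ranks, we see that $\rk \Psi_{a,\rho} = 0$ for $\rho \notin \bZ$, and that $\rk \Psi_{a,\rho} = \rk \Psi_{b,\rho}$. Two points collinear with $c$ can be compared through a third point off their line. So this rank does not depend on $a \in A \setminus \{c\}$.

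Suppose it is non-zero. Then for every $a \neq c$ the vector $\rho(c-a)$ is either a tangent weight at $F_a$ or of the form $a'-a$ with $a' \in A$. In both cases the point
\begin{equation*}
a + \rho(c-a) = c + (1-\rho)(a-c)
\end{equation*}
lies in the convex hull of $A$; in the first case we apply \eqref{eq:tangent-bound} to all one-parameter subgroups. Taking $a$ at maximal distance from $c$, we get $|1-\rho| \leq 1$. Thus $\rho \in \{1,2\}$. The two remaining ranks are opposite because $\rk \Psi = 0$.

(2) If $e \neq 0$, then $c \in M$. The class $\Theta = \Theta_2 \otimes \cL^{-2} \otimes \bC_{-2c}$ has pure weight zero on both $F_a$ and $F_b$. Put $\zeta = c_1^{\rT}(\cL \otimes \bC_a)$. Then
\begin{equation*}
H^\bullet_{\rT}(\Lambda,\bQ) = H^\bullet_{\rT}(\mathrm{pt},\bQ)[\zeta] \big/ \big( \zeta^{m_a} (\zeta+b-a)^{m_b} \big),
\end{equation*}
and $\zeta$ restricts to $h$ on $F_a$ and to $a-b$ at a point of $F_b$.

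Let $1 \leq j \leq \dim F_a$. Restriction to $F_a$ is injective in degree $2j$, and $\ch^{\rT}_j(\Theta)$ restricts to $\alpha h^j$ for some $\alpha \in \bQ$. So $\ch_j^{\rT}(\Theta) = \alpha \zeta^j$. Restricting to a point of $F_b$ gives $\alpha (a-b)^j = 0$, and hence $\alpha = 0$.
\end{proof}

\subsection{The index}
\label{subsection:end}

\begin{lemma}\label{lemma:bound}
We have $e \leq 1$.
\end{lemma}

\begin{proof}
We may assume $e \geq 1$. Let $a \in A \setminus \{c\}$, put $a^* = 2c-a$, and let $N \subset T_X|_{F_a}$ be the subbundle of weight $a^*-a$. With the convention that $m_{a^*} = 0$ for $a^* \notin A$, we have
\begin{equation*}
\Psi_{a,2} = [N] - m_{a^*} [\cL], \qquad \text{and so} \qquad \rk N = m_{a^*} - e.
\end{equation*}
In particular, $a^* \in A$. Exchanging $a$ and $a^*$ if necessary, we assume $m_a \geq m_{a^*}$.

By Lemma~\ref{lemma:tangent}(2), the total Chern class of $N \otimes \cL^{-1}$ on $F_a \cong \bP^{m_a-1}$ is $(1+h)^{-e}$. The coefficient of $h^{m_a-1}$ in this series is non-zero. Hence $m_a - 1 \leq \rk N = m_{a^*}-e \leq m_a - e$.
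\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:rank-three}]
By Lemma~\ref{lemma:tangent}(1), for $a \neq c$ the weight of $-K_X$ at $F_a$ is
\begin{equation*}
\sum_{b \in A} m_b (b-a) - e(c-a) = \Big( \sum_{b \in A} m_b b - ec \Big) - (n+1-e)a .
\end{equation*}
Take $a,b \in A$ not collinear with $c$. By Proposition~\ref{proposition:centre} there is an invariant line joining $F_a$ and $F_b$. On it $\cL$ has degree $1$ and $-K_X$ has degree $n+1-e$. Since $b_2(X) = 1$, the class $-K_X$ is numerically equivalent to $(n+1-e)\cL$.

Lemma~\ref{lemma:bound} gives $n+1-e \geq n$, so $X$ is a projective space or a quadric by Theorem~\ref{theorem:KO}(2). A smooth quadric has the Betti numbers of a projective space only in odd dimension.
\end{proof}

\end{document}
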